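\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\intr}{int}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Obar}{\overline{\Omega}}
\newcommand{\Ttil}{\widetilde{T}}
\newcommand{\CAT}{\mathrm{CAT}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[A boundary with no H\"older parametrization]{A hyperbolic group with
three-sphere boundary and no H\"older parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed smooth aspherical $4$-manifold whose fundamental group is
word hyperbolic with boundary $\bS^3$, and show that no homeomorphism from this
boundary onto the round sphere is H\"older continuous. The same estimate shows
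that the group is not quasi-isometric to any $\CAT(0)$ manifold. Thus Cannon's
conjecture has no analogue in dimension four, even when constant curvature is
weakened to nonpositive curvature in the sense of Alexandrov.
\end{abstract}
\maketitle

The fundamental group of a closed hyperbolic manifold remembers the sphere at
infinity of the universal cover. With this example as a model, Gromov attached a
boundary $\partial G$ to every word hyperbolic group $G$. Its points are
asymptotic classes of geodesic rays in a Cayley graph, and a \textit{visual
metric} on it is a metric comparable to $e^{-\kappa(\xi|\eta)}$, where
$\kappa>0$ and $(\xi|\eta)$ is the Gromov product. Any two visual metrics are
H\"older equivalent, so it makes sense to ask whether a map defined on
$\partial G$ is H\"older continuous.

Anderson and Schoen \cite{AS} showed in 1985 that pinched negative curvature
gives the sphere at infinity a H\"older structure. Bahuaud and Marsh \cite{BM}
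extended this to the whole compactification, by following geodesics outward from
a compact convex set and estimating how fast they separate. Such estimates show
that if $G$ is the fundamental group of a closed negatively curved manifold, then
sending a ray to its initial direction is a H\"older homeomorphism from
$\partial G$ onto a round sphere. We investigate the converse. Suppose that
$\partial G$ is a topological sphere. Does it admit such a parametrization? Does
$G$ come from a manifold of negative, or at least nonpositive, curvature?

For the circle the answers are yes, by work of Tukia, Gabai and Casson--Jungreis.
For $\bS^2$ they are yes by Cannon's conjecture, a proof of which has recently
been announced \cite{Cannon}. We settle the next case. By a \textit{$\CAT(0)$
manifold} we mean a complete $\CAT(0)$ space that is a topological manifold
without boundary; every Cartan--Hadamard manifold is one. Our main result is:

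\begin{theorem}\label{thm:main}
There is a closed smooth aspherical $4$-manifold $M$ whose fundamental group $G$
is word hyperbolic, with $\partial G$ homeomorphic to $\bS^3$, such that:
\begin{enumerate}
\item For every visual metric $d$ and every homeomorphism $h$ from $\partial G$
onto the round sphere there is $c>0$ such that, for all small $r$,
\[
\sup\{|h(\xi)-h(\eta)| : d(\xi,\eta)\le r\}\ \ge\ \frac{c}{\log(1/r)}.
\]
In particular $h$ is not H\"older continuous.
\item $G$ is not quasi-isometric to any $\CAT(0)$ manifold. In particular no
closed manifold homotopy equivalent to $M$ carries a locally $\CAT(0)$ metric or
a Riemannian metric of nonpositive curvature.
\end{enumerate}
\end{theorem}

We know of no earlier hyperbolic group with sphere boundary, in any dimension,
that has either property. Bartels, L\"uck and Weinberger \cite{BLW} proved that a
torsion-free hyperbolic group with boundary $\bS^{n-1}$, $n\ge6$, is the
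fundamental group of a closed aspherical manifold. They also gave nonsmoothable
examples, but these are locally $\CAT(-1)$. In dimension four, the manifolds
without Riemannian smoothings in \cite{DJL,Stadler} are locally $\CAT(0)$ and
their groups contain $\bZ^2$. Lytchak, Nagano and Stadler \cite{LNS} proved that
$\CAT(0)$ $4$-manifolds are homeomorphic to $\bR^4$. This excludes Davis's
manifolds \cite{Davis83} that are not simply connected at infinity, but says
nothing when the boundary is a sphere. Our theorem does not concern actions on
$\CAT(0)$ spaces that are not manifolds; for that problem see \cite{NoCAT0}.

The idea of the proof is to turn the outward comparison of \cite{AS,BM} into an
obstruction. Seen from a fixed convex set, small objects at infinity must shrink
at a definite rate, whereas Bing's nested solid tori \cite{Bing} can only be
shrunk slowly. This slowness is well known. It underlies the free group actions
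of Freedman and Skora \cite{FSk}, the metric spheres of Semmes \cite{Semmes} and
the estimates of Freedman and Starbird \cite{FSt}. What we add is a way to place
such an action inside a hyperbolic group with sphere boundary, and a form of the
obstruction that needs no smooth structure.

The paper is arranged as follows. Section \ref{sec:notation} contains notation
and basic estimates. In Section \ref{sec:free} we construct an action of a free
group on $\bS^3$, and in Section \ref{sec:manifold} we build $M$ from it. In
Section \ref{sec:top} we show that the boundary is a sphere. Section
\ref{sec:bing} measures how slowly Bing's tori shrink, and in Section
\ref{sec:reg} we complete the proof of Theorem \ref{thm:main}.

\section{Notation and basic estimates}\label{sec:notation}

In this section we collect the tools used later. We refer to \cite{BH} for
$\CAT(0)$ spaces and hyperbolic groups. A compact metric space is
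\textit{acyclic} if it has the \v Cech cohomology of a point.

Let $Y$ be a $\CAT(0)$ manifold with base point $o$, and let
$\overline Y=Y\cup\partial Y$. For $z\in\overline Y$ we write $[o,z]$ for the
geodesic segment or ray from $o$ to $z$. The \textit{shadow} of a set
$A\subset Y$ is the set of $\zeta\in\partial Y$ such that $[o,\zeta]$ meets $A$.
The first part of the next lemma replaces the Jacobi field comparison of
\cite{BM}. The second is a duality argument in the spirit of \cite{Thurston}.

\begin{lemma}\label{lem:cat0}
Let $p\ne o$, put $r=2d(o,p)$, and define $\varphi_p(z)=d(p,[o,z])$ for
$z\in\overline Y$.
\begin{enumerate}
\item If $x,x'\in Y$ are at distance at least $R\ge r$ from $o$, then
$|\varphi_p(x)-\varphi_p(x')|\le (r/R)\,d(x,x')$. On the shadow of $x$ the
function $\varphi_p$ is equal to $\varphi_p(x)$.
\item For $0\le c<d(o,p)$ the set $\{\zeta\in\partial Y:\varphi_p(\zeta)\le c\}$
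is acyclic. In particular the shadow of $p$ is nonempty and connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\nu(z)$ of $[o,z]$ nearest to $p$ is unique, depends continuously on
$z$, and lies within $r$ of $o$. The points of $[o,x]$ and $[o,x']$ at distance
$R$ from $o$ are at most $d(x,x')$ apart. By convexity those at distance
$s\le r$ are at most $(s/R)\,d(x,x')$ apart. This proves (1).

For (2), let $A=\{z\in\overline Y:\varphi_p(z)\le c\}$. Sliding $z$ back to
$\nu(z)$ deforms $A$ within itself into the closed $c$-ball about $p$, so $A$ is
contractible. The set $Y\setminus A$ is star-shaped about $o$. Hence
$H_*(Y,Y\setminus A)=0$, and Alexander duality gives $H_c^*(A\cap Y)=0$. This
group is $\check H^*(A,A\cap\partial Y)$, so $A\cap\partial Y$ is acyclic.
\end{proof}

A compact metric space is $UV^\infty$ if it is nonempty and connected and all of
its pro-homotopy groups vanish. In finite dimensions this is the same as being
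cell-like. We use the following known results.
\begin{itemize}
\item[(F1)] If a surjection of compact metric spaces has $UV^\infty$ fibres, then
its domain is $UV^\infty$ if and only if its image is. An inverse limit of
$UV^\infty$ spaces is $UV^\infty$. See \cite{DS}.
\item[(F2)] A cell-like map between closed $3$-manifolds is a uniform limit of
homeomorphisms (\cite{Armentrout,Siebenmann} and the Poincar\'e conjecture). The
inverse limit of a sequence of such maps $\bS^3\to\bS^3$ is $\bS^3$ \cite{Brown}.
\item[(F3)] In a $\CAT(1)$ piecewise spherical closed PL manifold, every open
ball $B(\xi,\pi)$ of radius $\pi$ is an open cell. See \cite[\S3b]{DJ}, and
\cite[Appendix, Lemma A]{Sw} for a complete proof.
\end{itemize}
The complement of an open cell in a sphere of the same dimension is cellular,
and so $UV^\infty$.

Let $y$ be a point of a metric polyhedral complex and $\xi$ a direction at $y$.
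We write $\cE(y,\xi,s)$ for the space of unit speed local geodesics of length $s$
that start at $y$ in a direction at distance at least $\pi$ from $\xi$. Suppose
that these paths lie in a conical neighbourhood with apex $y_0$ and link $L'$.
There are three possibilities.
\begin{itemize}
\item[(a)] The paths reach $y_0$ before time $s$. Then
$\cE\cong L'\setminus B(\xi',\pi)$, where $\xi'$ is the direction from which they
arrive, or $\xi'=\xi$ if $y=y_0$.
\item[(b)] The direction $\xi$ is radial and (a) fails. Then $\cE$ is a point.
\item[(c)] We have $y\neq y_0$ and $\xi$ is not radial. Each path then projects
to a local geodesic of $L'$ and lies in the sector over it. When the sector is
developed onto the model plane, the path is determined by $d(y_0,y)$, $s$ and the
angle between $\xi$ and the radius. So projection identifies $\cE$ with a space
$\cE(y',\xi',s')$ of paths in $L'$.
\end{itemize}
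The following is a local form of an argument from \cite{DJ,Sw}.

\begin{lemma}\label{lem:ext}
In a locally finite piecewise spherical complex whose links are $\CAT(1)$ PL
spheres, every space $\cE(y,\xi,s)$ is $UV^\infty$.
\end{lemma}

\begin{proof}
We use induction on the dimension. The paths sweep out a compact set, so there is
$\epsilon>0$ such that each $\epsilon$-ball centred in this set lies in a conical
neighbourhood. The fibres of the restriction
$\cE(y,\xi,s_1+s_2)\to\cE(y,\xi,s_1)$ have the form $\cE(y',\xi',s_2)$. By (F1)
we may therefore assume $s<\epsilon$. Case (a) follows from (F3), case (b) is
trivial, and case (c) follows by induction. In dimension one, (c) does not occur.
\end{proof}

\section{A free group of homeomorphisms}\label{sec:free}

In this section we construct an action on $\bS^3$ of the kind introduced in
\cite{FSk}, and show that its quotient bounds an aspherical $4$-manifold.

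Let $a\cup b_1\cup b_2$ be the Borromean rings, and write $N(\cdot)$ for a closed
tubular neighbourhood. A \textit{Bing double} is a pair of solid tori placed in a
solid torus as $N(b_1)$ and $N(b_2)$ are placed in
$\bS^3\setminus\intr N(a)$. Each of the two runs along an arc of the core and
back, and they clasp at both ends. By symmetry any of the three rings can play
the role of $a$.

Replace $a$ by two untwisted parallel copies $a_1,a_2$, and let $E$ be the
exterior of the resulting four-component link. Choose PL homeomorphisms $t_1,t_2$
of $\bS^3$ with
\[
t_i\big(\bS^3\setminus\intr N(a_i)\big)=N(b_i).
\]
By the ping-pong lemma they generate a free group $F$. It acts freely, properly
and cocompactly on the open set $\Omega=\bigcup_{f\in F}fE$. The translates $fE$
with $|f|<k$ fill the complement of the interior of a disjoint union $U_k$ of
solid tori. Each component of $U_k$ contains three components of $U_{k+1}$, its
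\textit{children}. They form one of two patterns:
\begin{itemize}
\item a Bing double together with a thickened meridian, as in the exterior of
$a_i$;
\item a Bing double with one member replaced by two parallel copies, as in the
exterior of $b_i$.
\end{itemize}
Collapsing each component of $\bigcap_kU_k$ to a point gives the end
compactification $\Obar=\Omega\cup\Lambda$, where $\Lambda=\partial F$. If
$f_n\to\lambda\in\Lambda$, then $f_nx\to\lambda$ uniformly for $x$ in compact
subsets of $\Omega$.

\begin{prop}\label{prop:shrink}
For every $k$ there is a homeomorphism $\bS^3\to\Obar$ that agrees with the
quotient map outside $U_k$.
\end{prop}

\begin{proof}
We follow \cite{Bing}. By Bing's shrinking criterion \cite[\S5]{Daverman}, it
suffices to find, for each $\epsilon>0$ and each component $U$ of any $U_j$, a
homeomorphism supported in $U$ after which all descendants of $U$ in some
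generation have diameter less than $\epsilon$.

First squeeze the children of $U$ into a thin concentric solid torus $U'$. Choose
meridian discs $D_1,\dots,D_m$ of $U'$ so that a connected subset of $U'$ meeting
at most one of them has diameter less than $\epsilon$. Call a solid torus
$V\subset U'$ \textit{tidy} if it meets the $D_i$ in meridian discs of $V$ whose
indices, read cyclically around $V$, first weakly increase and then weakly
decrease. The torus $U'$ is tidy.

Suppose that $V$ is tidy and meets at least two of the $D_i$. Cut its cyclic
sequence of indices into two monotone arcs, one omitting the largest index and
the other omitting the smallest. By an isotopy supported in $V$, move the two
clasps of the pattern in $V$ to the two cuts. If the pattern has a meridian, put
it at a cut as well. Each child now either misses all the discs or reads one
monotone arc followed by its reverse. So each child is tidy and meets fewer of
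the $D_i$ than $V$ does. After $m$ generations every descendant meets at most one
disc.
\end{proof}

Let $A_i$ and $B_i$ be the images in $\Obar$ of $N(a_i)$ and $N(b_i)$. For a word
$w=i_1\cdots i_n$ in the letters $1,2$, put $t_w=t_{i_1}\cdots t_{i_n}$ and
\[
T_w=t_{i_1}\cdots t_{i_{n-1}}B_{i_n}=t_w\big(\Obar\setminus\intr A_{i_n}\big).
\]
By Proposition \ref{prop:shrink} each $T_w$ is a solid torus, and $T_{w1},T_{w2}$
form a Bing double in it. Moreover, any finite number of the $T_w$ are polyhedra
for a suitable PL structure on the sphere $\Obar$. The tori $T_1,T_{11},\dots$
shrink to a point, which we call $\zeta_0$.

\begin{prop}\label{prop:K}
There is a compact aspherical PL $4$-manifold $K$ with $\pi_1K=F$ and
$\partial K=\Omega/F$, whose universal cover has boundary $\Omega$.
\end{prop}

\begin{proof}
The link $a_1\cup a_2$ is trivial. Let $K_0$ be the $4$-ball with open tubular
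neighbourhoods of standard discs $D_1,D_2$ spanning $a_1,a_2$ removed. Then $K_0$
is homotopy equivalent to a wedge of two circles, the meridians $x_1,x_2$ of the
discs. Its boundary is the union of $E$, the $N(b_i)$, and two solid tori
$D_i\times\bS^1$. The curve $\partial D_i$ is a meridian of
$\bS^3\setminus\intr N(a_i)$, so $t_i|\partial N(a_i)$ extends to a PL
homeomorphism $D_i\times\bS^1\to N(b_i)$. Let $K$ be obtained from $K_0$ by these
two identifications. Its boundary is $\Omega/F$.

Up to homotopy, $K$ is $K_0$ with a cylinder attached from $x_i$ to $b_i$ for
each $i$. Since $a\cup b_i$ is a trivial link, $b_i$ is null-homotopic in $K_0$.
So each cylinder fills $x_i$ with a disc and adds a circle. Hence $K$ is homotopy
equivalent to a wedge of two circles, corresponding to $t_1,t_2$, and $\pi_1E$
maps trivially to $\pi_1K$.
\end{proof}

\section{The closed manifold}\label{sec:manifold}

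In this section we apply Davis's reflection trick to $K$ and describe geodesics
in the resulting group.

By \cite[Proposition 2.13]{PS}, the $3$-manifold $\Omega/F$ has a PL
triangulation that is flag and in which every $4$-cycle has a diagonal. Both
properties pass to the lifted triangulation $\Delta$ of $\Omega$. Let $\cS$ be
the vertex set of $\Delta$, and let $\cS_0$ be a finite set of representatives
for its $F$-orbits. Let $W$ be the right-angled Coxeter group generated by $\cS$,
in which two generators commute when they are adjacent. Put
\[
\Gamma=W\rtimes F .
\]
Let $M$ be the union of copies of $K$ indexed by $(\bZ/2)^{\cS_0}$, glued by
reflections along the $3$-cells dual to the vertices of $\Delta/F$. By
\cite{Davis83} and \cite[Chapter 11]{DavisBook}, $M$ is a closed aspherical PL
manifold and $G=\pi_1M$ is the kernel of $\Gamma\to(\bZ/2)^{\cS_0}$. Since $M$
has dimension four it is smoothable. As $G$ has finite index in $\Gamma$, we work
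with $\Gamma$ from now on.

Let $X$ be the Davis complex of $W$. It is a $4$-dimensional $\CAT(0)$ cube
complex with vertex set $W$. The link $\Omega_v$ of each vertex $v$ is a copy of
$\Delta$, and all other points have PL spheres as links. The group $\Gamma$ acts
on $X$ with finitely many orbits of cubes, and the stabilizer of the vertex $o=1$
is $F$. The condition on $4$-cycles implies that $X$ is Gromov hyperbolic
\cite[Appendix I]{DavisBook}. We call the hyperplanes of $X$ \textit{walls}.

\begin{lemma}\label{lem:hyp}
The group $\Gamma$ is hyperbolic, and is hyperbolic relative to $F$.
\end{lemma}

\begin{proof}
An embedded edge loop of length $k$ in $X$ bounds a disc made of at most $k^2$
squares. Each edge lies in finitely many squares, and so in finitely many
embedded loops of length $k$. Thus the $1$-skeleton of $X$ is a fine hyperbolic
graph. Edge stabilizers have order two, because $F$ acts freely on $\cS$. So
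$\Gamma$ is hyperbolic relative to $F$ in the sense of \cite{Bowditch}. Since $F$
is hyperbolic, so is $\Gamma$ \cite[Corollary 2.41]{Osin}.
\end{proof}

We use the Cayley graph of $\Gamma$ for the generators $\cS_0\cup\{t_1,t_2\}$.
The orbit map $\gamma\mapsto\gamma o$ collapses the $t_i$-edges. It sends an edge
$\{\gamma,\gamma s\}$ to an edge crossing the wall of the reflection
$\gamma s\gamma^{-1}$, and this reflection exchanges $\gamma$ and $\gamma s$. A
path that crosses a wall twice can therefore be shortened by reflecting a
subpath. So \textit{a geodesic of the Cayley graph crosses each wall at most
once}, and its image is a geodesic of the $1$-skeleton of $X$.

In particular each coset $vF$ spans a convex tree, whose boundary
$\Lambda_v\subset\partial\Gamma$ is a copy of $\Lambda$. These sets are pairwise
disjoint, by relative hyperbolicity. We write $\Obar_v=\Omega_v\cup\Lambda_v$ for
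the corresponding copy of $\Obar$.

Consider a geodesic ray from $1$ to $\zeta\in\partial\Gamma$. If it crosses
finitely many walls, then $\zeta\in\Lambda_v$ for some $v$, and we put
$\beta(\zeta)=v$. Otherwise its image converges to a point
$\beta(\zeta)\in\partial X$. The orbit map is Lipschitz, so $\beta(\zeta)$ does
not depend on the ray. Distinct points of the second kind have distinct images,
because a geodesic line between them maps onto a geodesic line of the
$1$-skeleton.

Let $c_\zeta$ be the $\CAT(0)$ geodesic from $o$ to $\beta(\zeta)$. For a vertex
$v$ define $\delta_v\colon\partial\Gamma\to\Obar_v$ as follows. If
$\zeta\in\Lambda_v$, then $\delta_v(\zeta)=\zeta$. Otherwise $\delta_v(\zeta)$ is
the initial direction of the geodesic from $v$ to $\beta(\zeta)$.

\begin{lemma}\label{lem:cont}
Suppose that $\zeta_n\to\zeta$ in $\partial\Gamma$.
\begin{enumerate}
\item If $\beta(\zeta)\in\partial X$, then $c_{\zeta_n}\to c_\zeta$ uniformly on
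bounded intervals.
\item If $\zeta\in\Lambda_v$, then $\delta_v(\zeta_n)\to\zeta$, and $c_{\zeta_n}$
contains $v$ for large $n$.
\end{enumerate}
Moreover the maps $\delta_v$ are continuous, and every ray from $o$ is some
$c_\zeta$.
\end{lemma}

\begin{proof}
After passing to a subsequence, geodesic rays from $1$ to $\zeta_n$ converge to a
ray from $1$ to $\zeta$. In case (1), their images in $X$ share longer and longer
initial segments with the image of the limit ray. By the Morse lemma
$c_{\zeta_n}$ stays boundedly close to $c_\zeta$ for longer and longer times, and
(1) follows by convexity.

For the first claim in (2) we may assume that $v=o$ and $\zeta_n\notin\Lambda$.
The limit ray lies in $F$. So the $n$th ray leaves $F$ by an edge
$\{f_n,f_ns_n\}$ with $f_n\to\zeta$, crossing the wall of $f_n(s_n)\in\cS$. Let
$x$ be a later vertex of its image. The generators whose walls separate $o$ from
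$x$ span a simplex of $\Delta$. This simplex contains both $f_n(s_n)$ and the
initial direction of $[o,x]$. Hence $\delta_o(\zeta_n)$ lies in the closed star
of $f_n(s_n)$, and these stars converge to $\zeta$.

Now let $v\ne o$. For large $n$, either $\zeta_n\in\Lambda_v$ or
$\delta_v(\zeta_n)$ is at distance more than $\pi$ in $\Omega_v$ from the
direction of $[v,o]$. In both cases $c_{\zeta_n}$ contains $v$. This proves (2).
Continuity of $\delta_o$ follows from (1) and (2), and that of $\delta_v$ by
translation.

Finally, given a ray $c$, choose vertices $v_n$ boundedly close to $c(n)$ and
points $\zeta_n\in\Lambda_{v_n}$. Then $c_{\zeta_n}\to c$. Let $\zeta$ be a limit
of a subsequence of the $\zeta_n$. By (2) it lies in no $\Lambda_v$, so
$c=c_\zeta$ by (1).
\end{proof}

\section{The topology of the boundary}\label{sec:top}

In this section we show that $\partial\Gamma$ is a sphere. We record where
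geodesics leave larger and larger convex sets, as is done for locally finite
complexes in \cite{DJ,Fischer,Sw}.

The \textit{chamber} at a vertex $v$ is the set of points that no wall separates
from $v$. It is a cone, and radial projection identifies its frontier with
$\Omega_v$. Let $C\subset W$ be a finite set that contains $o$ and is convex in
the $1$-skeleton. Such sets exhaust $W$. Let $P_C$ be the union of the chambers
at points of $C$, and let $Z_C$ be the frontier of $P_C$, compactified by adding
$\Lambda_v$ for each $v\in C$.

Add the chambers of $P_C$ in order of word length. Each meets the union of the
earlier ones in a PL $3$-ball \cite{Davis83}. So $Z_C$ is a finite connected sum
of copies of $\Obar$, and is homeomorphic to $\bS^3$.

The set $P_C$ is an intersection of half-spaces, and a geodesic from $o$ crosses
each wall that it meets. So a geodesic from $o$ that leaves $P_C$ meets its
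frontier once, at a point depending continuously on the geodesic. Define
$q_C\colon\partial\Gamma\to Z_C$ by letting $q_C(\zeta)=\zeta$ if
$\beta(\zeta)\in C$, and otherwise letting $q_C(\zeta)$ be the point where
$c_\zeta$ leaves $P_C$. Every segment from $o$ extends to a ray. Hence $q_C$ is a
continuous surjection by Lemma \ref{lem:cont}.

\begin{prop}\label{prop:fibres}
The fibres of $q_C$ are $UV^\infty$.
\end{prop}

\begin{proof}
The fibre over a point of $\Lambda_v$ is a point. Any other fibre has the form
$Q=\{\zeta:y\in c_\zeta\}$. For $t\ge d(o,y)$, call two distinct points of $Q$
equivalent if their geodesics have length at least $t$ and agree on $[0,t]$. Let
$Q_t$ be the quotient space.

This relation is closed. Indeed, suppose that $\zeta_n\to\zeta$ and
$\zeta_n'\to\zeta'$, with $\zeta_n$ and $\zeta_n'$ equivalent. If $c_\zeta$ and
$c_{\zeta'}$ have length at least $t$, they agree on $[0,t]$ by Lemma
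\ref{lem:cont}. If instead $\zeta\in\Lambda_v$ with $d(o,v)<t$, then
$\delta_v(\zeta_n')=\delta_v(\zeta_n)\to\zeta$, so $\zeta'=\zeta$. Thus each
$Q_t$ is compact and metrizable. The first of these spaces is a point, and $Q$ is
their inverse limit.

By cocompactness there is $\epsilon>0$ such that every $2\epsilon$-ball of $X$
lies in a conical neighbourhood. By (F1) it suffices to show that the fibres of
$Q_{t+\epsilon}\to Q_t$ are $UV^\infty$. A nontrivial fibre consists of the
extensions by length $\epsilon$ of a segment of length $t$, together with
$\Lambda_v$ if these extensions reach a vertex $v$ before their end. We apply the
trichotomy of Section \ref{sec:notation}. Case (b) is trivial, case (c) is
covered by Lemma \ref{lem:ext}, and case (a) is covered by (F3) unless the apex
is a vertex $v$.

In that remaining case $\delta_v$ identifies the fibre with
$\Obar_v\setminus B(\xi',\pi)$. The ball $B(\xi',\pi)$ projects homeomorphically
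onto a ball of radius $\pi$ in the $\CAT(1)$ complex $\Delta/F$. So it is an open
$3$-cell by (F3), and its complement in the sphere $\Obar_v$ is cellular.
\end{proof}

We can now prove the topological part of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:top}
There is an $F$-equivariant homeomorphism $\partial\Gamma\to\Obar$ that is the
identity on $\Lambda$. In particular $\partial\Gamma$ is homeomorphic to $\bS^3$.
\end{theorem}

\begin{proof}
If $C\subset C'$, then $q_C$ is the composition of $q_{C'}$ with a continuous map
$Z_{C'}\to Z_C$. This map is cell-like by Proposition \ref{prop:fibres} and (F1).
The maps $q_C$ separate points, so $\partial\Gamma$ is the inverse limit of the
$Z_C$ along an exhausting sequence. By (F2) it is a $3$-sphere.

For $C=\{o\}$ we obtain an $F$-equivariant cell-like map
$q\colon\partial\Gamma\to\Obar$, with $q^{-1}(\Lambda)=\Lambda$. It induces a
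cell-like map of closed $3$-manifolds
$(\partial\Gamma\setminus\Lambda)/F\to\Omega/F$. By (F2) this map is homotopic to
a homeomorphism. Lifting the homotopy gives an equivariant homeomorphism
$\partial\Gamma\setminus\Lambda\to\Omega$ at bounded distance from $q$ in the
metric of $\Delta$. It extends continuously by the identity on $\Lambda$.
\end{proof}

From now on we identify $\partial\Gamma$ with $\Obar$. The elements $t_w^{-1}$
accumulate only in $A_1\cup A_2$, which is disjoint from $B_1\cup B_2$. So
$(\zeta|t_w^{-1})$ is bounded for $\zeta\in B_1\cup B_2$, uniformly in $w$. Since
$t_w$ has word length $|w|$, translating by $t_w$ gives
\begin{equation}\label{eqn:product}
(\zeta|t_w)\ge|w|-\mathrm{const}\qquad\text{for all }\zeta\in T_{w1}\cup T_{w2}.
\end{equation}
Hence for every visual metric there are $C_0,\kappa>0$ with
\begin{equation}\label{eqn:decay}
\diam T_w\le C_0e^{-\kappa|w|}.
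\end{equation}

\section{Bing doubles}\label{sec:bing}

In this section we show that the tori $T_w$ cannot shrink quickly as seen by a
function with acyclic sublevel sets. All surfaces are polyhedral, and are
transverse to the finitely many tori under discussion. A loop in a solid torus is
\textit{essential} if it is not null-homotopic there.

Let $T',T''$ be a Bing double in $T$. In the universal cover
$\Ttil=D^2\times\bR$ they lift to a chain of solid tori $V_i$, $i\in\bZ$, lying
alternately over $T'$ and $T''$. Consecutive members have linking number $\pm1$.

\begin{lemma}\label{lem:link}
A compact connected planar surface $P$, properly embedded in $\Ttil$, cannot
separate an essential loop of $V_i$ from an essential loop of $V_{i+1}$.
\end{lemma}

\begin{proof}
Regard a long piece of $\Ttil$ as a ball in $\bS^3$, and cap the boundary curves
of $P$ with disjoint discs outside this ball. The resulting sphere would separate
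two loops with nonzero linking number.
\end{proof}

Let $\Sigma$ be a finite union of disjoint $2$-spheres in $\Obar$, each coloured
red or blue. For a solid torus $U$, form the graph whose vertices are the
components of $U\setminus\Sigma$ and whose edges are the components of
$U\cap\Sigma$. Its fundamental group is a quotient of $\pi_1U=\bZ$, so it has at
most one cycle. The edges of the cycle are the components that do not separate
$U$, and every essential loop of $U$ crosses them all in cyclic order. If every
component of a properly embedded surface separates $U$, then by Mayer--Vietoris
the complementary pieces generate $H_1(U)$, so some essential loop misses the
surface.

Let $\iota(U)$ be the number of changes of colour around the cycle, or $0$ if
there is no cycle. The next lemma is a version of the interlacing count of Ancel
and Starbird \cite{AnSt}.

\begin{lemma}\label{lem:interlace}
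$\max\{\iota(T'),\iota(T'')\}\ge\iota(T)-2$.
\end{lemma}

\begin{proof}
We may assume that $\iota(T)>0$. An edge of the cycle of $T$ is dual to a
generator of $H^1(T)$, so it contains no essential loop. Hence these edges lift
to a sequence of compact planar surfaces $P_j$, $j\in\bZ$, each separating the
two ends of $\Ttil$. Let $I_i$ be the set of $j$ such that $P_j$ contains an edge
of the cycle of $V_i$.

Suppose that some $j$ lies in no $I_i$. Then every $V_i$ has an essential loop
missing $P_j$. These loops tend to the two ends of $\Ttil$ as $i\to\pm\infty$, so
two consecutive ones are separated by $P_j$. This contradicts Lemma
\ref{lem:link}. Thus the $I_i$ cover $\bZ$.

The cycle of $V_i$ determines a closed walk on the line whose edges are the
$P_j$. So $I_i$ is an interval, which the walk traverses in both directions. If
$m_i$ is the number of changes of colour in $I_i$, then $\iota(V_i)\ge2m_i$. The
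deck translates of $I_1$ and $I_2$ cover $\bZ$, so these two intervals omit at
most two adjacent pairs in each period. Therefore $m_1+m_2\ge\iota(T)-2$, and the
lemma follows.
\end{proof}

To use this count we need a supply of spheres. We obtain them from Haken's
finiteness theorem, following an idea of McMillan \cite{McMillan}.

\begin{lemma}\label{lem:spheres}
Let $\varphi\colon\bS^3\to[0,\infty)$ be continuous, and suppose that
$\{\varphi\le c\}$ is acyclic for $0<c\le1$. If $0<\lambda<\mu\le1$, then some
polyhedral $2$-sphere in $\{\lambda<\varphi<\mu\}$ separates
$\{\varphi\le\lambda\}$ from $\{\varphi\ge\mu\}$.
\end{lemma}

\begin{proof}
By duality each set $\{\varphi>c\}$ is nonempty and connected. So
$\{\varphi\ge\mu\}$ is connected, being a nested intersection of their closures.
Fix $\lambda<\lambda'<\mu'<\mu$. Choose connected compact polyhedral manifold
neighbourhoods $R\subset\{\varphi<\lambda'\}$ of $\{\varphi\le\lambda\}$ and
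$R'\subset\{\varphi>\mu'\}$ of $\{\varphi\ge\mu\}$. Let $H$ be the complement of
their interiors. Suppose that no sphere in $H$ separates $R$ from $R'$. Then $H$
is irreducible. By Haken's theorem \cite[Theorem III.20]{Jaco} there is $m$ such
that among any $m$ disjoint closed incompressible surfaces of positive genus in
$H$, two are parallel.

Choose $\lambda'<c_1<\dots<c_{m+1}<\mu'$, and compact polyhedral manifold
neighbourhoods $R_i\subset\{\varphi<c_{i+1}\}$ of $\{\varphi\le c_i\}$ for
$i\le m$. The inclusion $R_i\subset R_{i+1}$ factors through an acyclic set, so
it is zero on rational first homology.

If $\bigcup\partial R_i$ is compressible in $H$, there is a compressing disc
whose interior misses this union. Compression either cuts some $R_i$ along a disc
or adds a $2$-handle to it. In the first case the new $H_1(R_i)$ injects into the
old one, and in the second it is a quotient of the old one. So the $R_i$ remain
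nested, with inclusions that are zero on rational $H_1$. After finitely many
steps all boundary components are spheres or incompressible.

Some component $F_i$ of $\partial R_i$ separates $R$ from $R'$, and by assumption
it is not a sphere. Hence $F_i$ and $F_j$ are parallel for some $i<j$. Parallel
surfaces of positive genus in $\bS^3$ carry loops $\alpha\subset F_i$ and
$\alpha'\subset F_j$ with nonzero linking number. But $\alpha$ bounds rationally
in $R_j$, while $\alpha'$ can be pushed off $R_j$. This is a contradiction.
\end{proof}

We now prove the main estimate.

\begin{prop}\label{prop:slow}
Let $\varphi\colon\partial\Gamma\to[0,\infty)$ be continuous, with
$\varphi(\zeta_0)=0$. Suppose that $\{\varphi\le c\}$ is acyclic for $0<c\le1$,
and that $\{\varphi\le1\}$ lies in a $3$-ball in $T_1$. Then there is $c_0>0$
such that for every large $n$ some word $w$ of length $n$ has the following
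property. Every essential loop of $T_w$ passes in order through points
$x_0,\dots,x_n$ with
\[
|\varphi(x_j)-\varphi(x_{j-1})|\ge c_0/n,\qquad j=1,\dots,n .
\]
\end{prop}

\begin{proof}
\textit{Step 1. One torus crosses a whole interval of levels.} Let $\ell(w)$ be
the infimum of $\max\varphi$ over essential loops of $T_w$, truncated above at
$1$. Then $\ell(1)=1$, and $\ell(1\cdots1)\to0$ as the length grows. So
$\ell(u1)<\ell(u)$ for some word $u$. Let $\ell(u1)<\lambda<\mu<\ell(u)$, and let
$\Sigma_0$ be a sphere given by Lemma \ref{lem:spheres}. We claim that some
component of $\Sigma_0\cap T_{u2}$ does not separate $T_{u2}$.

Otherwise $T_{u2}$ has an essential loop $\alpha'$ missing $\Sigma_0$. Let $B$ be
the ball bounded by $\Sigma_0$ that contains $\{\varphi\le\lambda\}$. Its
interior contains an essential loop $\alpha$ of $T_{u1}$, but $B$ contains no
essential loop of $T_u$. So the component of $B\cap T_u$ containing $\alpha$ has
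a compact lift to the universal cover of $T_u$. The lifts of $\alpha$ and
$\alpha'$ give one essential loop in each $V_i$, and all of them miss the
frontier of this compact set. At least one lies inside it, and only finitely many
do. So two consecutive loops are separated by a component of the frontier. That
component is planar, contradicting Lemma \ref{lem:link}.

\textit{Step 2. Counting changes of colour.} Divide $[\ell(u1),\ell(u)]$ into
$4n+1$ equal intervals. Apply Lemma \ref{lem:spheres} to the even-numbered ones,
and colour the resulting $2n$ nested spheres alternately. The values of $\varphi$
on different spheres differ by at least $c_0/n$, where
$c_0=(\ell(u)-\ell(u1))/5$. By Step 1 the cycle of $T_{u2}$ has an edge on each
sphere. It therefore runs from the innermost sphere to the outermost and back,
and $\iota(T_{u2})\ge2(2n-1)$. Repeated use of Lemma \ref{lem:interlace} gives a
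word $w$ of length $n$ with
\[
\iota(T_w)\ge2(2n-1)-2(n-1)=2n .
\]
Every essential loop of $T_w$ then meets red and blue spheres alternately at
least $2n$ times.
\end{proof}

\section{Regularity of the boundary}\label{sec:reg}

In this section we compare Proposition \ref{prop:slow} with the rates of
shrinking forced by a H\"older map and by a $\CAT(0)$ manifold.

\begin{theorem}\label{thm:holder}
Every homeomorphism $h$ from $\partial\Gamma$ onto the round sphere satisfies the
inequality in Theorem \ref{thm:main}(1).
\end{theorem}

\begin{proof}
Let $\varphi(\zeta)$ be a large multiple of $|h(\zeta)-h(\zeta_0)|$. Its sublevel
sets up to level $1$ are small balls, so Proposition \ref{prop:slow} applies. For
each large $n$ we obtain a word $w$ of length $n$ with $\diam h(T_w)\ge c/n$,
where $c>0$ is independent of $n$. By \eqref{eqn:decay},
$\diam T_w\le C_0e^{-\kappa n}$. Given a small $r$, take the least $n$ with
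$C_0e^{-\kappa n}\le r$.
\end{proof}

By the comparison described in the introduction, this already excludes Riemannian
metrics of negative curvature. In nonpositive curvature the inward contraction at
depth $n$ is only of order $1/n$, so diameters are not enough. We use the total
variation of $\varphi$ instead.

\begin{theorem}\label{thm:cat0}
The group $\Gamma$ is not quasi-isometric to any $\CAT(0)$ manifold.
\end{theorem}

\begin{proof}
Suppose that $f\colon\Gamma\to Y$ is a quasi-isometry to a $\CAT(0)$ manifold.
Then $Y$ is proper and Gromov hyperbolic, and we identify $\partial Y$ with
$\partial\Gamma$. Let $o=f(1)$. Choose $p$ on $[o,\zeta_0]$ so far out that
$d(o,p)>1$ and the set $\{\varphi_p\le1\}\cap\partial Y$ lies in a $3$-ball in
$T_1$. By Lemma \ref{lem:cat0}(2), Proposition \ref{prop:slow} applies to
$\varphi=\varphi_p$. Let $n$ be large, and let $w$ be the word that it provides.
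We construct an essential loop of $T_w$ that violates its conclusion.

Write $T_w=tB_j$, where $t$ corresponds to the first $n-1$ letters of $w$, and
put $y=f(t)$. Below, $C$ denotes constants that depend only on $f$ and $Y$. By
\eqref{eqn:product} and the Morse lemma, every ray from $o$ to a point of $T_w$
passes within $C$ of $y$. Also $d(o,y)\ge n/C-C$. The maps $x\mapsto f(tx)$ are
quasi-isometries with the same constants as $f$, and they send $1$ to $y$. Hence,
for Gromov products based at $1$ and at $y$,
\begin{equation}\label{eqn:uniform}
(\xi|\eta)/C-C\ \le\ (t\xi|t\eta)_y\ \le\ C(\xi|\eta)+C .
\end{equation}

\textit{Step 1. A polygon of bounded length.} Fix a visual metric on
$\partial\Gamma$ and an essential loop $\gamma$ in the interior of $B_j$. Choose
$\epsilon>0$ so that every loop uniformly within $2\epsilon$ of $\gamma$ is an
essential loop of $B_j$. Let $m$ be a constant to be chosen, and put
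$\tau=d(o,y)+m$. Cut $\gamma$ at points $\xi_1,\dots,\xi_N$ into arcs of diameter
less than $\epsilon$, and let $z_i$ be the point of $[o,t\xi_i]$ at distance
$\tau$ from $o$. By \eqref{eqn:uniform} we can make the cuts, depending on $m$
and $j$ but not otherwise on $w$, so fine that $d(z_i,z_{i+1})\le C$ for all $i$
modulo $N$. Let $\sigma$ be the closed geodesic polygon through the $z_i$.

If $\zeta$ lies in the shadow of the side $[z_i,z_{i+1}]$, then $[o,\zeta]$
passes within $C$ of $z_i$. So $(\zeta|t\xi_i)_y\ge m-C$. Using
\eqref{eqn:uniform}, we now fix $m$ so large that this forces
$d(t^{-1}\zeta,\xi_i)<\epsilon$.

The polygon $\sigma$ has length at most $NC$ and stays at distance at least
$\tau-C$ from $o$. By Lemma \ref{lem:cat0}(1), the total variation of $\varphi$
along $\sigma$ is at most
\begin{equation}\label{eqn:variation}
\frac{2\,d(o,p)\,NC}{\tau-C},
\end{equation}
which tends to $0$ as $n\to\infty$.

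\textit{Step 2. Lifting the polygon to infinity.} Subdivide the sides of $\sigma$
into arcs on each of which $\varphi$ oscillates by less than $c_0/8n$. Choose a
point in the shadow of each division point, taking $t\xi_i$ over $z_i$. Shadows
of points are nonempty and connected by Lemma \ref{lem:cat0}(2), and they vary
upper semicontinuously. So the shadow of each arc is compact and connected. Since
$\partial Y$ is a manifold, consecutive chosen points can be joined by a path in
an arbitrarily small neighbourhood of this shadow. These paths form a loop
$\gamma'$.

Take the neighbourhoods small enough. Then by Step 1 the loop $t^{-1}\gamma'$,
suitably parametrized, is within $2\epsilon$ of $\gamma$. So $\gamma'$ is an
essential loop of $T_w$. By Lemma \ref{lem:cat0}(1), the values of $\varphi$ on
each of the paths are within $c_0/4n$ of its value at the starting point of the
corresponding arc of $\sigma$.

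Proposition \ref{prop:slow} gives $n$ successive changes of $\varphi$ along
$\gamma'$, each of size at least $c_0/n$. These yield $n$ successive changes
along $\sigma$, each of size at least $c_0/2n$. So the total variation along
$\sigma$ is at least $c_0/2$. For large $n$ this contradicts
\eqref{eqn:variation}.
\end{proof}

The manifold $M$ was constructed in Section \ref{sec:manifold}, and its
fundamental group $G$ has finite index in $\Gamma$. Theorem \ref{thm:main}
therefore follows from Lemma \ref{lem:hyp} and Theorems \ref{thm:top},
\ref{thm:holder} and \ref{thm:cat0}.

\end{document}
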